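\documentclass[12pt,oneside]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\down}[1]{\left\lfloor #1\right\rfloor}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\qq}{\mathbin{\sim_{\scriptscriptstyle{\mathbb Q}}}}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{conjecture}[subsection]{Conjecture}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\theoremstyle{remark}
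\newtheorem{remark}[subsection]{Remark}

\title{The largest log canonical threshold in large dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $1-1/d_n$ be the largest $n$-dimensional log canonical threshold
below $1$. We prove that for all large $n$ the number $d_n$ is an
integer and $d_{n+1}=d_n(d_n+1)$, the recursion predicted by Koll\'ar.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a variety with log canonical singularities and let $F\ne0$
be an effective Weil $\QQ$-Cartier divisor on $X$. The \textit{log
canonical threshold} $c(X,F)$ is the largest $c$ for which $(X,cF)$ is
log canonical. Denote by $\TT_n$ the set of these numbers for
$\dim X=n$. It satisfies the ascending chain condition \cite{HMX}, so
we can define a rational number $d_n$ by
\[
\max\bigl(\TT_n\cap[0,1)\bigr)=1-1/d_n .
\]
Put $q_1=2$ and $q_{n+1}=q_n(q_n+1)$. This gives $2,6,42,1806,\dots$,
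and the numbers $q_n+1$ are terms of Sylvester's sequence.

\begin{conjecture}[{Koll\'ar, see \cite[8.16]{Ko2}, \cite{Ko3}}]
\label{conj}
$d_n=q_n$ for all $n$.
\end{conjecture}

The closest earlier results are the following.
\begin{enumerate}
\item
The conjecture holds for $n\le3$ \cite{Ko1}. For surfaces with more
general boundaries the analogous gaps are computed in \cite{HS}.
\item
Prokhorov \cite{Pr} proved that $5/6$ is the largest accumulation point
of $\TT_3$ and proposed extending this to higher dimensions. The
accumulation points of $\TT_{n+1}$ are now known to form the set
$\TT_n\setminus\{1\}$ (\cite{MP}, \cite{HMX}). So the largest one is
$1-1/d_n$, and what remains of the problem is to find $d_n$.
\item
Hypersurfaces $\sum z_i^{a_i}=0$ in $\CC^n$ have no thresholds in
$(1-1/q_n,1)$. This is Curtiss's theorem on unit fractions (see
\cite{So}).
\end{enumerate}

The argument of \cite{HMX} is by contradiction and gives no upper bound
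for $d_{n+1}$ in terms of $d_n$. We show that the predicted relation
between them holds exactly, with at most finitely many exceptions.

\begin{theorem}
\label{main}
There is an $n_0$ such that for all $n\ge n_0$ the number $d_n$ is an
integer and
\[
d_{n+1}=d_n(d_n+1).
\]
\end{theorem}

Along the way we find that the same numbers control volumes. Recall
that the \textit{standard} coefficients are $1$ and $1-1/k$,
$k=1,2,\dots$.

\begin{theorem}
\label{vol}
Let $(V,B)$ be an $m$-dimensional projective log canonical pair with
standard coefficients such that $K_V+B$ is big. Then
\[
\operatorname{vol}(K_V+B)\ge d_{m+2}^{\,-(1+o(1))m},
\]
where $o(1)$ depends only on $m$ and tends to $0$ as $m\to\infty$.
\end{theorem}

\begin{remark}
(i) We do not prove Conjecture \ref{conj} in full: neither $n_0$ nor the
initial value $d_{n_0}$ is determined.

(ii) The smallest volume in Theorem \ref{vol} is expected to be
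$q_{m+2}^{-m}$ (see \cite{HMX1}). Thus Conjecture \ref{conj} implies
this expectation up to a factor $1+o(1)$ in the exponent.

(iii) Theorem \ref{main} is a geometric counterpart of the theorem of
Kova\v c and Tang \cite{KT} that the best approximations of a rational
number from below by sums of $n$ unit fractions are eventually greedy.
We do not use their result.
\end{remark}

One inequality in Theorem \ref{main} comes from a well-known
construction.

\begin{example}
\label{ex-1}
By Proposition \ref{local} below and the index one cover of $F$, we can
write $1-1/d_n=c(X,\{f=0\})$ for a function $f$ on a klt germ $X$. For
an integer $s>d_n$ we have
\[
c\bigl(X\times\CC,\{f+u^s=0\}\bigr)=1-1/d_n+1/s .
\]
Indeed, up to scaling $u$, the function $f+u^s$ is a general combination
of $f$ and $u^s$, and these become monomials on a log resolution of $f$
(cf. \cite[8.21]{Ko2}). Taking $s=\down{d_n}+1$ we get
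\begin{equation}
\label{greedy}
d_{n+1}\ge d_n(d_n+1),\quad\text{with equality only if } d_n\in\ZZ .
\end{equation}
So Theorem \ref{main} says that a single function $f$ on a germ of
dimension $n_0$ accounts for all higher dimensions. For every $n>n_0$
the largest element of $\TT_n$ below $1$ is the threshold of
$f+\sum_{i=n_0}^{n-1}u_i^{d_i+1}$. The largest accumulation point of
$\TT_n$ is obtained by letting the last exponent tend to infinity.
\end{example}

To prove the other inequality we undo this construction. A threshold
near the top of $\TT_n$ gives a Fano orbifold. In Section \ref{small}
we find a divisor of very small degree on it. That argument loses a
factor $e^{O(n^2)}$, which is harmless because $d_n$ grows doubly
exponentially. Once the divisor exists, Lemma \ref{descent} lowers the
dimension with no loss at all.

\section{Preliminary results}
We work over $\CC$ and use the notation of \cite{Ko5}. We freely use
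the MMP with scaling, small $\QQ$-factorializations and ample models of
big klt pairs \cite{BCHM}, as well as inversion of adjunction
\cite[Th.~4.9]{Ko5}. A divisor is \textit{$\QQ$-effective} if it is
$\QQ$-linearly equivalent to an effective one. The normalization of $F$
is denoted by $F^\nu$. A \textit{pluriform} of $(X,B)$ is a section of
$k(K_X+B)$ for a sufficiently divisible $k$.

\begin{proposition}[{\cite[Lemma 4.1]{Pr}}]
\label{local}
The threshold of an effective Weil $\QQ$-Cartier divisor $D$ with
respect to an lc pair $(X,\Delta)$ of dimension $\le n$ with standard
coefficients belongs to $\TT_n$. If positive, it is attained on a
$\QQ$-factorial klt $n$-fold without boundary.
\end{proposition}

In particular, if $(X,\Delta+cD)$ is lc for some $c>1-1/d_n$, then so
is $(X,\Delta+D)$. Here is another consequence. Let $(X,\Delta+D)$ be
projective and lc, with $\Delta$ standard, $D$ reduced and ample, and
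$K_X+\Delta+cD\equiv0$, where $0<c<1$. On the affine cone defined by
$D$, the cone over $D$ has threshold $c$ with respect to the cone over
$\Delta$. Hence
\begin{equation}
\label{cone}
c\in\TT_{\dim X+1}.
\end{equation}

\subsection{The different}
\label{diff}
Let $(X,S+B)$ be lc, where $S$ is prime and all nonzero coefficients of
$B$ are $\ge1/2$. By Shokurov's formula (see \cite[2.4]{Pr}), each
coefficient of $\Diff_{S^\nu}(B)$ is $1$ or $1-(1-b)/k$, where $k$ is a
positive integer and $b$ is $0$ or a coefficient of $B$. Along a
divisor contained in a component of $B$ with coefficient $b>1/2$, it
has the second form with this $b$.

\subsection{Orbifolds}
An \textit{orbifold} is a projective klt pair $(V,\Delta)$ with
$\Delta=\sum(1-1/m_P)P$, where $P$ runs over all prime divisors and
the $m_P$ are positive integers. Integral combinations of the $P/m_P$
are called \textit{$\Delta$-integral} divisors. Their group modulo
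principal divisors is denoted by $\Cl(V,\Delta)$.

\subsection{Seshadri constants}
\label{sesh}
For a big $\QQ$-divisor $L$, let $\varepsilon(L)$ be the supremum of
the ratios $s/k$ such that $H^0(kL)$ generates $s$-jets at a general
point. It depends only on the section ring, increases with it, and
satisfies $\operatorname{vol}(L)\ge\varepsilon(L)^{\dim}$. On a point
we put $\varepsilon=\infty$.

Let $L$ be ample. Then $\varepsilon(L)$ is the maximum over smooth
points $y$ of $\inf_{C\ni y}L\cdot C/\mult_yC$, and the maximum is
attained at very general $y$. Let $F$ be a subvariety not contained in
the singular locus. Suppose that, near its generic point, $F$ is the
common support of some effective divisors $\qq L$, each of multiplicity
$\ge\mu$ along $F$. Testing curves through a very general point of $F$
gives
\begin{equation}
\label{lift}
\varepsilon(L)\ge\min\{\mu,\ \varepsilon(L|_{F^\nu})\}.
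\end{equation}

\begin{theorem}[{\cite{AI}; (iii) goes back to \cite{EKL}}]
\label{minima}
Let $L$ be an ample $\QQ$-divisor on a projective variety of dimension
$N$ and let $y$ be a very general point. Let $\mathbf B_t$ be the
common support of all effective $\Xi\qq L$ with $\mult_y\Xi>t$. Put
$\lambda_j=\min\{t\mid\dim_y\mathbf B_t\ge j\}$. Then
\begin{enumerate}
\item[(i)]
$\lambda_1\le\dots\le\lambda_N$ do not depend on $y$, and
$\lambda_1=\varepsilon(L)$;
\item[(ii)]
$L^N\le N!\,\lambda_1\cdots\lambda_N$;
\item[(iii)]
if $F\ni y$ is a component of $\mathbf B_t$, then
$\mult_F\Xi\ge\mult_y\Xi-t$ for every effective $\Xi\qq L$.
\end{enumerate}
\end{theorem}

\subsection{}
Let $Q_m$ be the supremum of $1/\varepsilon(K_V+B)$ over all pairs as in
Theorem \ref{vol}. It is finite by effective birationality
\cite[Th.~1.3]{HMX}. It suffices to take the supremum over orbifolds
with $K_V+\Delta$ ample: pass to a log resolution, replace each
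coefficient $1$ by $1-1/s$ with $s\gg0$, and take the ample model. For
$m\ge0$ put
\[
R_m=\max\{d_{m+1},Q_1,\dots,Q_{m-1}\},\qquad \Pi_m=R_1\cdots R_m .
\]

\section{Lemmas}
The first two lemmas are versions of the passage between local and
global thresholds used in \cite{Pr}, \cite{MP} and \cite{HMX}. Call a
coefficient \textit{$n$-large} if it lies in $(1-1/d_n,1)$.

\begin{lemma}
\label{CY}
Let $(X,B)$ be a projective lc pair with $K_X+B\equiv0$ whose
coefficients are standard or $n$-large. Assume that the reduced sum $D$
of the $n$-large components is not zero. Then
\begin{enumerate}
\item[(i)] $\dim X\ge n$;
\item[(ii)] if $\dim X=n$ and $D$ supports an effective ample divisor,
then $(X,B)$ is klt.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\pi\colon(W,B_W)\to(X,B)$ be a $\QQ$-factorial dlt model, let
$D_W$ be the proper transform of $D$, and let $0<\eta\ll1$.

(i) Suppose that $\dim X<n$. The $(K_W+B_W-\eta D_W)$-MMP ends with a
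Mori fibre space on which $D$ is relatively ample. By Proposition
\ref{local}, the pair stays lc there when the $n$-large coefficients
are raised to $1$. Replace them instead by a common weighted average
$c$ for which the log canonical divisor is trivial on the general
fibre. Then $c$ is $n$-large and $c\in\TT_n$ by \eqref{cone}, a
contradiction.

(ii) By (i) and \ref{diff}, $D_W$ is disjoint from $\down{B_W}$. The
fibres of $\pi$ are connected, so the pull-back of our ample divisor is
supported on $D_W$. Thus $D_W$ is big. If $\down{B_W}\ne0$, run the
$(K_W+B_W-\eta\down{B_W})$-MMP. On the general fibre of the resulting
Mori fibre space both $D$ and $\down B$ are ample. If the fibre has
dimension $\ge2$, they meet, and adjunction contradicts (i). Otherwise
we have a boundary of degree $2$ on $\PP^1$ with one coefficient $1$,
one in $(1/2,1)$ and all others $\ge1/2$. This is impossible.
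\end{proof}

\begin{lemma}
\label{pseff}
Let $(X,B)$ be a projective $\QQ$-factorial dlt pair of dimension $n$
with standard coefficients and $K_X+B$ big. Let $D\le\down B$ be
reduced. Then $K_X+B-tD$ is pseudoeffective for $0\le t\le1/d_{n+1}$.
If $\down B-D$ is big, this holds for $0\le t\le1/d_n$.
\end{lemma}
\begin{proof}
Otherwise, for some $t$ strictly below the stated bound, the
$(K_X+B-tD)$-MMP ends with a Mori fibre space $X'$. The pair $(X',B')$
is lc by Proposition \ref{local}, and $K_{X'}+B'$ is relatively ample.
So $K_{X'}+B'-t'D'$ is relatively trivial for some $0<t'<t$. The
general fibre contradicts Lemma \ref{CY}.
\end{proof}

\begin{lemma}
\label{boundary}
Let $(X,B)$ be a projective log smooth pair of dimension $m$ with
standard coefficients, such that $K_X+B$ and $\down B$ are big. Then
$\varepsilon(K_X+B)\ge1/R_m$. Moreover, there is an lc pair $(X',B')$
with standard coefficients, birational to $X$, such that $K_{X'}+B'$ is
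ample, $\down{B'}\ne0$, and every pluriform of $(X',B')$ is a pluriform
of $(X,B)$.
\end{lemma}
\begin{proof}
Resolve the base locus of a large multiple of $\down B$ and add the
exceptional divisors to $B$. Then $\down B$ supports an effective free
and big divisor $M$. Replace the coefficients $1$ outside $\Supp M$ by
$1-1/s$ with $s\gg0$. Now $B$ is $\QQ$-linearly equivalent to a klt
boundary, so the ample model $(X',B')$ exists. Since $M$ is big, some
component $S$ of $M$ survives on $X'$. By Lemma \ref{pseff},
$K_{X'}+B'-tS$ is $\QQ$-effective for rational $0<t<1/d_{m+1}$. The
different on $S^\nu$ is standard by \ref{diff}. Now apply \eqref{lift}
with $F=S$.
\end{proof}

\begin{lemma}
\label{subadj}
Let $L$ be an ample $\QQ$-divisor on a normal projective variety $X$.
Let $\Theta,\Xi\ge0$ be $\QQ$-divisors with $\Xi\qq\xi L$ and
$K_X+\Theta+\Xi\qq bL$. Let $F$ be a subvariety near whose generic
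point $X$ is smooth, $\Theta=0$, and $(X,\Xi)$ is lc with lc centre
$F$. Let $\Sigma$ be a reduced divisor on $F^\nu$ lying over the
non-klt locus of $(X,\Theta)$. Then
$b'L|_{F^\nu}-K_{F^\nu}-\Sigma$ is $\QQ$-effective for every rational
$b'>b$.
\end{lemma}
\begin{proof}
After a small perturbation of $\Xi$ and $b$, there is only one lc place
$E$ over the generic point of $F$. On a log resolution write
$K_E+\Theta_E$ for the restriction of the pull-back of
$K_X+\Theta+\Xi$. Kawamata's subadjunction (\cite{Ka},
\cite[\S8.6]{Ko4}) gives
\[
bL|_{F^\nu}\qq K_{F^\nu}+B_F+M_F .
\]
Here $B_F\ge0$ is the discriminant of $(E,\Theta_E)\to F^\nu$ and $M_F$
is the push-forward of a nef divisor. It remains to check that
$B_F\ge\Sigma$.

Let $p'$ be a general point of a component $P$ of $\Sigma$, with image
$p\in X$. By the connectedness theorem, the union of the non-klt
divisors on the resolution has connected fibre over $p$. By assumption
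this fibre meets such a divisor other than $E$. The fibre of $E$ over
$p'$ is open and closed in its fibre over $p$, so it also meets a
non-klt divisor $E'\ne E$. Since $E\cap E'$ does not dominate $F$, we
get a component of $\Theta_E$ with coefficient $\ge1$ and image $P$.
Hence $P$ has coefficient $\ge1$ in $B_F$.
\end{proof}

\begin{definition}
A \textit{triple of level $n$} consists of a $\QQ$-factorial orbifold
$(V,\Delta)$ of dimension $n-1$ and Picard number one, and a prime
divisor $D\not\subset\Supp\Delta$, such that $(V,\Delta+D)$ is lc and
\[
K_V+\Delta+D\equiv rD,\qquad 0<r<1 .
\]
As $(V,\Delta)$ is log Fano, $\Cl(V,\Delta)$ is finitely generated of
rank one. The \textit{invariants} of the triple are
\[
x=1/r,\qquad w=[\Cl(V,\Delta):\ZZ D],\qquad a=rw .
\]
A class numerically equivalent to $\beta D$, $\beta>0$, generates a
subgroup of index $\beta w$. In particular $a$ is a positive integer.
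By \eqref{cone}, $1-r\in\TT_n$, so $x\le d_n$.
\end{definition}

\begin{lemma}
\label{normal}
Let $(A,\Delta)$ be an orbifold of dimension $k\ge1$ and let $E$ be an
effective ample $\Delta$-integral divisor. Assume that
$K_A+\Delta+(1-u)E$ is lc and numerically trivial, where
$0<2u<1/d_k$. Then there is a triple of level $k+1$ such that $r\le u$
and $w$ is at least the order of the torsion of $\Cl(A,\Delta)/\ZZ E$.
\end{lemma}
\begin{proof}
By log canonicity $E$ is a sum of distinct divisors $P/m_P$, so its
components have the $k$-large coefficients $1-u/m_P$. Take a small
$\QQ$-factorialization and run the $(K_A+\Delta)$-MMP. By Lemma
\ref{CY}(i) it ends with a variety $V$ of Picard number one, and
$(V,\Delta+E)$ is lc by Proposition \ref{local}.

Suppose that $E$ is reducible on $V$, and let $E_0$ be its summand of
least degree. Then $K_V+\Delta+E-u'(E-E_0)\equiv0$ with $u'\le2u$,
contrary to Lemma \ref{CY}(ii). So $E=D/m_D$ on $V$. Deleting $D$ from
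$\Delta$, we get a triple with $r=u/m_D$ and
$w=|\Cl(V,\Delta)/\ZZ E|$.

A torsion element of $\Cl(A,\Delta)/\ZZ E$ which vanishes on $V$ is
represented by a $\QQ$-linearly trivial divisor contracted by
$A\dashrightarrow V$. Such a divisor is zero, so the torsion injects.
\end{proof}

\begin{corollary}
\label{extremal}
For $n\ge2$ there is a triple of level $n$ with $x=d_n$.
\end{corollary}
\begin{proof}
Write $1-1/d_n=c(X,F)$ with $X$ klt and $\QQ$-factorial. Take an
inductive blow-up $Y\to X$ \cite[2.6]{Pr}, that is, a plt blow-up which
extracts one lc place $S$; it exists by \cite{BCHM}. The centre of $S$
is a point, for otherwise a hyperplane section would give
$c(X,F)\in\TT_{n-1}$. Apply Lemma \ref{normal} to $(S,\Diff_S(0))$,
$E=F_Y|_S$ and $u=1/d_n$. This is allowed since $d_n>2d_{n-1}$ by
\eqref{greedy}.
\end{proof}

\begin{lemma}
\label{descent}
Let $(V,\Delta,D)$ be a triple of level $n\ge3$ and let $P$ be a prime
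divisor, with $P/m_P\equiv\beta D$. Then
\begin{enumerate}
\item[(i)] $r+\beta\ge1/d_{n-1}$;
\item[(ii)] if $2(r+\beta)<1/d_{n-2}$, there is a triple of level $n-1$
whose invariants satisfy $x'\ge1/(r+\beta)$ and $w'\ge\beta w$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $\beta<1$, so $P\ne D$. Put $B=\Delta+P/m_P+D$. By
\cite[Th.~3.1]{KK} there is a $\QQ$-factorial modification
$\pi\colon W\to V$ extracting only divisors of discrepancy $\le-1$ for
$(V,B)$, such that $(W,B_W)$ is dlt. Here $B_W$ is the proper transform
of $B$ plus the reduced exceptional divisor. The map $\pi$ is crepant
over $V\setminus P$. The divisors $\Sigma=\Supp\pi^*P$ and
$K_W+B_W\ge\pi^*(K_V+\Delta+D)$ are big. Pushing forward to $V$, we see
that $K_W+B_W-tD_W$ is not pseudoeffective for $t>r+\beta$. So (i)
follows from Lemma \ref{pseff}.

For (ii), use the ascending chain condition to choose a rational $t$
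with
\begin{equation}
\label{choice}
r+\beta<t<1/(2d_{n-2}),\qquad
\TT_{n-1}\cap(1-t,\,1-r-\beta)=\varnothing .
\end{equation}
Run the $(K_W+B_W-tD_W)$-MMP to a Mori fibre space $X\to Z$. Denote
the transforms on $X$ by $B_X$, $D$ and $\Sigma$.

\textit{The pair $(X,B_X)$ is lc.} Since $V\setminus P$ is affine, the
map $X\setminus\Sigma\to V\setminus P$ is a morphism. It is crepant, so
the pair is lc off $\Sigma$. Let $S$ be a component of $\Sigma$. The
different of $B_X-S-tD$ on $S$ is dlt. Its coefficients are
$(n-2)$-large along $D\cap S$ and standard elsewhere. Raising the
former to $1$ gives the different of $B_X-S$. This is lc by Proposition
\ref{local}, applied on a small $\QQ$-factorialization of $S$.
Inversion of adjunction proves the claim.

\textit{The shape of $X$.} As $K_X+B_X$ is big, $K_X+B_X-t'D$ is
trivial over $Z$ for some $0<t'<t$. The big divisor $\Sigma$ meets the
general fibre, so this fibre has dimension $>n-2$ by Lemma \ref{CY}.
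Thus $X$ has Picard number one. Lemma \ref{CY}(ii) on $A^\nu$ and
inversion of adjunction give the following.
\begin{itemize}
\item[$(*)$]
If $A\ne E$ are components of $\down{B_X}$ and $K_X+B_X\equiv uE$ with
$u\le t'$, then $(X,B_X-uE)$ is plt near $A$.
\end{itemize}
Any two divisors on $X$ meet. So, taking $E=D$, we get
$\down{B_X}=S+D$ and $\Sigma=S$. Write $B_X=\Delta_X+S+D$.

No prime divisor $P'\ne P$ of $V$ is contracted on $X$. Otherwise a
function with divisor $kP'-lP$, $k>0$, would have neither zeros nor
poles on $X\setminus S$, and would be constant. Hence $X\setminus S$
and $V\setminus P$ are isomorphic in codimension one, and
\begin{equation}
\label{index}
[\Cl(X,\Delta_X):\ZZ S]=[\Cl(V,\Delta):\ZZ\,P/m_P]=\beta w .
\end{equation}

\textit{Restriction to the smaller component.} Write
$\{S,D\}=\{A,E\}$ with $\deg A\le\deg E$. Then $K_X+B_X\equiv uE$ with
$u\le t'$, and $\ZZ E$ has index $\ge\beta w$ by \eqref{index}. By
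$(*)$, $A$ is normal and $\Delta_A=\Diff_A(\Delta_X)$ makes it an
orbifold. The description of plt pairs in codimension two
\cite[2.3, 2.4]{Pr} shows that restriction defines a map
\[
\Cl(X,\Delta_X)\longrightarrow\Cl(A,\Delta_A).
\]
This map is injective. Indeed, a nonzero class in the kernel is
torsion. It defines a nontrivial connected cyclic cover of $X$ whose
ramification indices divide the multiplicities of $\Delta_X$, and which
splits over the generic point of $A$. But the preimage of $A$ is ample,
hence connected, and it is normal because the pulled back pair is plt
near it. So it is irreducible, a contradiction.

Now Lemma \ref{normal}, applied to $(A,\Delta_A)$ and $E|_A$, gives a
triple of level $n-1$ with $w'\ge\beta w$ and $r'<t$. Since
$1-r'\in\TT_{n-1}$, we have $r'\le r+\beta$ by \eqref{choice}.
\end{proof}

\section{Small divisors}
\label{small}

\subsection{Notation}
Let $\dim V=m\ge2$. We treat two cases together.
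\begin{itemize}
\item[(I)]
$(V,\Delta)$ is an orbifold with $K_V+\Delta$ ample. We put $D=0$,
$x=0$, $a=1$ and $\Lambda=\ZZ(K_V+\Delta)$.
\item[(II)]
$(V,\Delta,D)$ is a triple of level $m+1$, and $\Lambda=\Cl(V,\Delta)$.
\end{itemize}
In both cases $H=K_V+\Delta+D$ is ample and $[\Lambda:\ZZ H]=a$. Put
\[
\sigma=\max\{x,\ 1/\varepsilon(H)\},\qquad \nu=\sigma^mH^m\ge1,
\]
and in case (II) put $\delta=\sigma/x\ge1$. Define a nondecreasing
sequence by $\rho_0=1$ and, for $j\ge1$,
\[
\rho_j=
\begin{cases}
R_j&\text{in case (I)},\\
\max\{R_{j-1},\ \min\{R_j,\delta\}\}&\text{in case (II)}.
\end{cases}
\]
Let $\varpi=\rho_1\cdots\rho_{m-1}$. We write $A\preceq B$ if
$A\le e^{cm^2}B$ for an absolute constant $c$.

\begin{proposition}
\label{key}
There is an absolute constant $c_0$ with the following property. If
$\sigma>e^{c_0m^2}\varpi\rho_{m-1}$, then there are a big effective
$\Delta$-integral divisor $\Gamma$ and a rational number $\theta$ such
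that $\theta H-\Gamma$ is $\QQ$-effective and
\[
1\le a\theta\preceq\varpi/\nu .
\]
\end{proposition}

The proof occupies the rest of this section. As in \cite{HMX1} and
\cite{HMX}, we use induction on moving lc centres. Here, however, the
centres are taken on a cone over $V$.

\subsection{The cone}
Let $\mathcal A=\bigoplus_{\lambda\in\Lambda}H^0(V,\down\lambda)$ and
$Y=\Spec\mathcal A$. This is a normal variety of dimension $N=m+1$ with
vertex $o$. It is a Seifert cone over the cover of $V$ defined by the
torsion of $\Lambda$ (see \cite[\S\S3.1, 9.3]{Ko5}). The group
$G=\Spec\CC[\Lambda]$ acts on $Y$, and $G$-invariant Weil divisors
correspond to $\Delta$-integral divisors on $V$. We call a subvariety
\textit{conical} if it is invariant under the identity component
$\CC^*$ of $G$. Normalize degrees by $\deg H=1$; they lie in
$\frac1a\ZZ$.

In case (II) the preimage $D_Y$ of $D$ is given by an element
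$f\in\mathcal A$ of degree $x$. In case (I), $D_Y=\varnothing$. The
divisor $K_Y+D_Y$ is trivialized by a homogeneous form $\Omega$ of
degree $-1$. The open set $Y^\circ=Y\setminus(D_Y\cup\{o\})$ is klt
with Cartier canonical class, hence canonical. In case (I) the vertex
is not klt. Since $(V,\Delta+D)$ is lc,
\begin{equation}
\label{logpoles}
\begin{array}{c}
\text{for $h\in H^0(V,kH)$, the form $h\Omega^k$ has poles}\\
\text{of order $\le k$ along all divisors on all models of $Y$.}
\end{array}
\end{equation}

Let $\bar Y=Y\cup V_\infty$ be the projective cone. Let $L$ be the
ample $\QQ$-divisor supported on $V_\infty$ with
$H^0(\bar Y,kL)=\mathcal A_{\le k}$. Then
\[
L^N=aH^m,\qquad K_{\bar Y}+V_\infty\qq(1-x)L .
\]
Let $y$, $\mathbf B_t$ and $\lambda_1,\dots,\lambda_N$ be as in Theorem
\ref{minima} for $(\bar Y,L)$.

\begin{lemma}
\label{gauss}
$\sigma\preceq1+1/\lambda_1$.
\end{lemma}
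\begin{proof}
Put $\tau=1+3N/\lambda_1$. On a resolution of $\bar Y$, the system
$|K+\lceil tL\rceil|$ separates two very general points for
$t>2N/\lambda_1$, by Kawamata--Viehweg vanishing. Dividing its sections
by $\Omega$, we see that $\mathcal A_{\le\tau}$ generates the field
$\CC(Y)$. In case (II) these quotients are divisible by $f$, so
$x\le\tau$.

Take a homogeneous basis of $\mathcal A_{\le\tau}$ and algebraically
independent elements $z_1,\dots,z_N$ in it. The Jacobian
$J=dz_1\wedge\dots\wedge dz_N/\Omega$ is a homogeneous element of
$\mathcal A$ of degree $\le1+N\tau$. Let $\mathcal H$ consist of the
basis and $J$. Put $\partial_i=z_i\,\partial/\partial z_i$ and, for
$h\in\mathcal H$,
\[
c_{hi}=\partial_ih/h=z_iJ_{hi}/(hJ),
\]
where $J_{hi}\in\mathcal A$ is the Jacobian with $z_i$ replaced by $h$.
Numerator and denominator have the same class in $\Lambda$. So $c_{hi}$
is a rational function on $V$, given by a pencil of degree
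$\le2+2N\tau$. We claim that the field $\Bbbk$ generated by the
$c_{hi}$ has transcendence degree $m$. Granting this, one of the
pencils is nonconstant on any curve through a very general point of
$V$. Then $1/\varepsilon(H)\le2+2N\tau$, and the lemma follows.

For the claim we use the classical description of the fibres of the
Gauss map of a subvariety of a torus. Suppose that the space
$\mathfrak t$ of derivations of $\CC(Y)$ vanishing on $\Bbbk$ has
dimension $\ge2$. Since $\partial_jc_{hi}=\partial_ic_{hj}$, a
derivation $\sum e_j\partial_j$ lies in $\mathfrak t$ if and only if
$\sum e_j\,dc_{hj}=0$ for all $h$. These linear equations are defined
over $\Bbbk$. So $\mathfrak t$ has a basis of derivations $\xi$ with
$\xi h/h\in\Bbbk$ for all $h\in\mathcal H$.

Map $Y$ birationally onto its image in the torus with coordinates
$h\in\mathcal H$. We have just shown that the components of the general
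fibres of the map given by $\Bbbk$ have translation invariant tangent
spaces. Hence they are dense in cosets of subtori. Subtori are
countable, so one subtorus of dimension $\ge2$ preserves the closure of
the image. It acts on $\CC(Y)$, and all $h\in\mathcal H$ and
$\Omega=dz_1\wedge\dots\wedge dz_N/J$ are eigenvectors.

Choose a one-dimensional subtorus fixing $\Omega$. Birationally
$Y=\CC^*\times Y'$, and $\Omega$ has simple poles along $\{0\}\times Y'$
and $\{\infty\}\times Y'$. Some $h\in\mathcal H$ has nonzero weight, so
it has a pole along one of these divisors. A power of $h$ contradicts
\eqref{logpoles}.
\end{proof}

\subsection{}
\label{leaves}
Call $j\in\{1,\dots,m\}$ a \textit{jump} if
$\lambda_{j+1}\ge2\lambda_j$. For a jump $j$, fix a $j$-dimensional
component $F_j\ni y$ of $\mathbf B_{\lambda_j}$. Let $\mathcal L_i$ be
the system of effective $\Xi\qq L$ with $\mult_y\Xi>3\lambda_i/4$. Its
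base locus has dimension $<i$ at $y$. By Theorem \ref{minima}(iii), for
$i>j$ its members have multiplicity $\ge\lambda_i/4$ along $F_j$. In
particular $F_j$ is a component of the base locus of
$\mathcal L_{j+1}$.

\begin{lemma}
\label{link}
If $j$ is a jump and $F_j$ is not conical, then
$\sigma\preceq\rho_j(1+1/\lambda_{j+1})$.
\end{lemma}
\begin{proof}
Put $F=F_j$ and $b=1+5N/\lambda_{j+1}$. By Lemma \ref{gauss} and
\eqref{lift},
\begin{equation}
\label{sigmaF}
\sigma\preceq b+1/\varepsilon(L|_{F^\nu}).
\end{equation}
General members of $\mathcal L_{j+1}$ give a divisor $\Xi\qq\xi L$ with
$\xi\le4N/\lambda_{j+1}$, such that $(\bar Y,\Xi)$ is lc at the generic
point of $F$ and has $F$ as an lc centre.

Let $\tilde F$ be a resolution of $F$ on which the reduced preimage
$\tilde\Sigma$ of $\bar Y\setminus Y^\circ$ has simple normal
crossings. The divisor $\tilde\Sigma$ is big, since it supports the
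pull-back of $L$. So is $K_{\tilde F}+\tilde\Sigma$. Indeed, $F$ passes
through a very general point, so it is a general member of a covering
family, which we may take generically finite over $\bar Y$. The forms
\eqref{logpoles} are regular on resolutions of $Y^\circ$. Their
pull-backs to the family therefore restrict to pluriforms of
$(\tilde F,\tilde\Sigma)$. These define the projection
$F\dashrightarrow V$, which is generically finite onto its image
because $F$ is not conical.

Write the push-forward of $\tilde\Sigma$ to $F^\nu$ as $\Sigma+D_F$,
where $D_F$ is the part over $D_Y$. Lemma \ref{subadj} with
$\Theta=V_\infty$ shows that, for a rational $b'$ with $1+\xi<b'<b$,
\begin{equation}
\label{eff}
(b'-x)L-K_{F^\nu}-\Sigma\quad\text{and}\quad xL-D_F
\quad\text{are $\QQ$-effective on $F^\nu$}
\end{equation}
(for the second divisor use $f$). By Lemma \ref{boundary},
$1/\varepsilon(L|_{F^\nu})\le bR_j$. Hence $\sigma\preceq bR_j$, which
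settles case (I).

In case (II), apply the second part of Lemma \ref{pseff} to
$(\tilde F,\tilde\Sigma)$ and the components of $\tilde\Sigma$ over
$D_Y$. It gives
\[
\bigl(K_{F^\nu}+\Sigma+(1-1/d_j)D_F\bigr)\cdot L^{j-1}\ge0 .
\]
By \eqref{eff}, it follows that $x\le bd_j\le bR_{j-1}$.

If $f$ is constant on $F$, then $D_F=0$ and the same inequality gives
$x\le b$. Then $\sigma=\delta x\le\delta b$, so
$\sigma\preceq b\min\{R_j,\delta\}$.

If $f$ is not constant on $F$, let $F'$ be the closure of a component
of $F\cap\{f=c\}$ for very general $c$. For $j\ge2$ it is a non-conical
lc centre of $\Xi+\overline{\{f=c\}}$, it passes through a very general
point, and it misses $D_Y$. The argument above, applied to $F'$, gives
$1/\varepsilon(L|_{F'^\nu})\le bR_{j-1}$. This holds trivially for
$j=1$. Since $\frac1x\overline{\{f=c\}}\qq L$, inequality \eqref{lift}
on $F^\nu$ yields
\[
1/\varepsilon(L|_{F^\nu})\le\max\{x,\ bR_{j-1}\}=bR_{j-1}.
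\]
So $\sigma\preceq bR_{j-1}$ by \eqref{sigmaF}.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
The constants implied by $\preceq$ below do not depend on $c_0$,
provided $c_0$ is large. Let $0\le j\le m-1$, and suppose that no $F_i$
with $i\le j$ is conical. Let $i\le j$ be the largest jump, or $i=0$ if
there is none. Lemmas \ref{gauss} and \ref{link} and the hypothesis on
$\sigma$ give $\lambda_{i+1}\preceq\rho_i/\sigma$. As
$\lambda_{j+1}\le2^m\lambda_{i+1}$, we get
\begin{equation}
\label{lambda}
\lambda_{j+1}\preceq\rho_j/\sigma .
\end{equation}

\subsubsection{}
No $F_j$ is conical. Otherwise take the least such $j$, and let
$W\subset V$ be the image of $F_j$. The coordinate ring of the cone
$F_j\cap Y$ contains the image of $H^0(V,\down{kH})$ on $W$ for every
integer $k\ge0$. Hence
\[
L^j\cdot F_j\ge H^{j-1}\cdot W\ge\sigma^{1-j}.
\]
On the other hand, general members of
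$\mathcal L_N,\dots,\mathcal L_{j+1}$ meet properly at $y$. Intersect
them successively, keeping only the components through $y$. This gives
$L^N\ge(L^j\cdot F_j)\prod_{i>j}(\lambda_i/4)$. By Theorem
\ref{minima}(ii) and \eqref{lambda},
\[
L^j\cdot F_j\preceq\lambda_1\cdots\lambda_j\preceq\varpi\sigma^{-j}.
\]
So $\sigma\preceq\varpi$, contrary to the hypothesis.

\subsubsection{}
Now \eqref{lambda} holds for all $j\le m-1$. Since $L^N=aH^m$, Theorem
\ref{minima}(ii) gives
\[
a\nu/\varpi\preceq\lambda_N,\qquad\text{while}\qquad
\lambda_m\preceq\rho_{m-1}/\sigma .
\]
By the hypothesis, $\lambda_N>4\lambda_m$. So $m$ is a jump and $F=F_m$
is a non-conical prime divisor. By \ref{leaves} we can write
$L\qq\mu F+F^*$, where $\mu\ge\lambda_N/4>\lambda_m$ and $F^*\ge0$ does
not contain $F$.

\subsubsection{}
A very general point of $Y$ lies on a translate $gF$, $g\in G$, and
does not lie on $G\cdot(F\cap\Supp F^*)$. If it lay on two distinct
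translates, the corresponding translates of $\mu F+F^*$ would have no
common component through it. This would give $\lambda_m\ge\mu$. So the
translate is unique, and we obtain an equivariant rational map
$Y\dashrightarrow G/G_F$, where $G_F$ is the finite stabilizer of $F$.
As $Y$ is irreducible, $G/G_F\simeq\CC^*$. Thus the translates of $F$
are the level sets of a homogeneous rational function $\ell$, which we
may take of positive degree.

The zero divisor $Z$ of $\ell$ on $\bar Y$ does not contain $V_\infty$,
and $Z\sim F$. It corresponds to an effective $\Delta$-integral divisor
$\Gamma$ on $V$, and $\Gamma-(\deg\ell)H$ is $\QQ$-effective. In
particular $\Gamma$ is big. Since $L-\mu Z$ is $\QQ$-effective, some
nonzero element of some $\mathcal A_{\le k}$ vanishes on $k\mu Z$. Its
homogeneous components do so as well. Hence $\theta H-\Gamma$ is
$\QQ$-effective for $\theta=1/\mu$. Finally,
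$\theta\ge\deg\ell\ge1/a$ and
$\theta\le4/\lambda_N\preceq\varpi/(a\nu)$.\qed

\section{Proof of the main theorem}
We first show that $R_{n-1}$ and $d_n$ grow at the same rate. This will
allow us to apply Lemma \ref{descent} repeatedly.

\begin{lemma}
\label{Qm}
For $m\ge2$ we have
$Q_m\preceq\Pi_{m-1}\max\bigl\{R_{m-1},\ d_{m+1}^{1/m}R_m^{1-1/m}\bigr\}$.
\end{lemma}
\begin{proof}
Consider case (I), so $\varpi=\Pi_{m-1}$. We may assume that
Proposition \ref{key} applies. Take a log resolution of
$(V,\Delta+\Gamma)$, and give coefficient $1$ to the exceptional
divisors and to the components of $\Gamma$. Lemma \ref{boundary}
provides a pair $(X',B')$ with $M=K_{X'}+B'$ ample, and a component $S$
of $\down{B'}$. Let $A_S$ be the log discrepancy of $S$ for
$(V,\Delta)$. Let $\tau$ be the supremum of the multiplicities along
$S$ of effective divisors $\qq H$.

Choose $\Gamma'\ge\Gamma$ with $\Gamma'\qq\theta H$. Every pluriform of
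$(X',B')$ is a pluriform of $(V,\Delta+\Gamma')$. So $(1+\theta)H-M$ is
$\QQ$-effective on a common resolution. Also $S$ has log discrepancy
$\le0$ for $(V,\Delta+\Gamma')$, whence $A_S\le\theta\tau$. By
adjunction $M^{m-1}\cdot S\ge R_m^{1-m}$. Therefore
\[
\tau R_m^{1-m}\le H\cdot M^{m-1}\le(1+\theta)^{m-1}H^m .
\]

Next, $A_S+\tau\ge1/d_{m+1}$. To see this, take a log resolution of
$(V,\Delta)$ containing $S$, and give coefficient $1$ to $S$ and to the
exceptional divisors. For rational $A_S<t<1/d_{m+1}$, Lemma \ref{pseff}
with $D=S$ yields an effective divisor $\qq H$ of multiplicity
$\ge t-A_S$ along $S$.

Together these give $1/d_{m+1}\le(1+\theta)^mH^mR_m^{m-1}$. Since
$\theta,\nu\ge1$, we get
\[
\sigma^m=\nu/H^m\le(2\theta\nu)^m\,d_{m+1}R_m^{m-1}.
\]
It remains to recall that $\theta\nu\preceq\Pi_{m-1}$.
\end{proof}

\subsection{}
\label{II}
Let us restate case (II) for a triple of level $n=m+1$. Lemma
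\ref{boundary} gives $\sigma\le R_{n-1}$. We have
$\rho_j/R_{j-1}=\min\{R_j,\delta\}/\min\{R_{j-1},\delta\}$ and $R_0=2$,
so $\varpi\le2\delta\Pi_{n-3}$. Recall that $\sigma=\delta x$ and
$a=rw$. If the hypothesis of Proposition \ref{key} fails, then
\begin{equation}
\label{alt1}
x\preceq\Pi_{n-3}\,\rho_{n-2}.
\end{equation}
If it holds, a component of $\Gamma$ gives a prime divisor $P$ with
$P/m_P\equiv\beta D$, where
\begin{equation}
\label{alt2}
\beta\le r\theta\preceq\Pi_{n-3}R_{n-1}/(xw).
\end{equation}

\begin{lemma}
\label{growth}
The sequence $2^{-n}\log d_n$ increases to a finite limit $\alpha>0$.
Put $t_n=e^{\alpha2^n}$. Then
\[
d_n\le t_n,\qquad R_{n-1}=t_n^{1+o(1)},\qquad
\Pi_{n-2}=t_n^{1+o(1)} .
\]
\end{lemma}
\begin{proof}
The sequence increases by \eqref{greedy}. Apply \ref{II} to a triple
with $x=d_n$ (Corollary \ref{extremal}). Inequality \eqref{alt1} gives
$d_n\preceq\Pi_{n-2}$. In \eqref{alt2} we have $w\ge x$, and
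$\beta\ge1/(2d_{n-1})$ by Lemma \ref{descent}(i). So in both cases
$d_n^2\preceq\Pi_{n-2}R_{n-1}$. Also $Q_{n-2}\preceq\Pi_{n-2}$ by Lemma
\ref{Qm}. As $R_{n-1}=\max\{d_n,Q_{n-2},R_{n-2}\}$, it follows that
$R_{n-1}\preceq\Pi_{n-2}$.

Put $p_m=2^{-m-2}\log\Pi_m\ge0$. We have shown that
$p_{m+1}\le p_m+O(m^22^{-m})$. So $p_m$ tends to a finite limit
$\gamma$, and
\[
2^{-m-1}\log R_m=2p_m-p_{m-1}\longrightarrow\gamma .
\]
Thus $\alpha\le\gamma$. Suppose that $\alpha<\gamma$. Then
$R_{m+1}=Q_m$ for large $m$, and Lemma \ref{Qm} gives
\[
\log\frac{R_{m+1}}{\Pi_m}\le O(m^2)+
\max\Bigl\{\log\frac{R_{m-1}}{R_m},\
\frac1m\log\frac{d_{m+1}}{R_m}\Bigr\}\le-\frac{c\,2^m}{m}
\]
for some $c>0$. Hence $p_{m+1}\le p_m-c/(8m)$ for all large $m$. This
is impossible because the harmonic series diverges. So $\alpha=\gamma$.
\end{proof}

In particular $Q_m\le R_{m+1}=d_{m+2}^{1+o(1)}$. By \ref{sesh}, this
proves Theorem \ref{vol}.

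\subsection{Main assumption}
From now on we consider triples of level $n$ with
\[
x\ge t_n^{0.9}\qquad\text{and}\qquad 4xw\ge t_n^{1.99}.
\]
We call them \textit{high}. For large $n$, a triple with $x=d_n$ is
high.

\begin{lemma}
\label{high}
There is an $n_1$ with the following property. For each $n>n_1$, the
invariants of high triples of level $n$ take only finitely many values.
For each such triple there is a high triple of level $n-1$ with
\begin{equation}
\label{step}
w\le x'(a+w'),\qquad a\le w',\qquad 4x'w'\ge\sqrt{4xw}.
\end{equation}
\end{lemma}
\begin{proof}
We use Lemma \ref{growth} and $t_{n-1}=t_n^{1/2}$. For a high triple,
$\delta\le R_{n-1}/x\le t_n^{0.1+o(1)}$. So
$\rho_{n-2}\le\max\{R_{n-3},\delta\}\le t_n^{1/4+o(1)}$, and
\eqref{alt1} would give $x\le t_n^{3/4+o(1)}$. Hence for large $n$ we
have \eqref{alt2}, that is,
\begin{equation}
\label{beta}
\beta\le t_n^{3/2+o(1)}/(xw)\le t_n^{-0.48}.
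\end{equation}
Then $r+\beta\le t_{n-1}^{-0.9}<1/(2d_{n-2})$, so Lemma
\ref{descent}(ii) applies. The new triple has $x'\ge t_{n-1}^{0.9}$.

By Lemma \ref{descent}(i), $r+\beta\ge t_n^{-1/2}\ge2r$. So
$\beta\ge r$ and $\beta\ge t_n^{-1/2}/2$. With \eqref{beta}, the second
inequality bounds $xw$ in terms of $n$, and hence bounds the integers
$a\le w$. Finally,
\begin{gather*}
w=\frac{a+\beta w}{r+\beta}\le x'(a+w'),\qquad a=rw\le\beta w\le w',\\
4x'w'\ge\frac{4\beta w}{r+\beta}\ge2w\ge\sqrt{4xw}.
\end{gather*}
In particular the new triple is high.
\end{proof}

\subsection{}
For each large $n$, start from a triple with $x=d_n$ and apply Lemma
\ref{high} down to level $n_1$. At level $j$ we have
\[
4xw\ge(4d_n^2)^{2^{j-n}},
\]
and the right side tends to $t_j^2$ as $n\to\infty$. The invariants at
each level take finitely many values. So a diagonal argument gives an
infinite sequence $(x_j,w_j,a_j)$, $j>n_1$, such that the $a_j$ are
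positive integers, $w_j=a_jx_j$, and
\begin{equation}
\label{path}
x_j\le d_j,\quad 4x_jw_j\ge t_j^2,\quad
w_{j+1}\le x_j(a_{j+1}+w_j),\quad a_{j+1}\le w_j .
\end{equation}

\subsubsection{}
Choose $k$ with $a_k$ minimal. For $j\ge k$ put
$z_j=w_j/\sqrt{a_ja_k}$. Then $z_k=x_k$, $z_j\ge x_j$ and
$z_j^2=x_jw_j/a_k$. The function $s\mapsto(s+w_j)/\sqrt s$ decreases on
$(0,w_j]$, and $a_k\le a_{j+1}\le w_j$. So by \eqref{path}
\[
z_{j+1}\le\frac{x_j(a_{j+1}+w_j)}{\sqrt{a_{j+1}a_k}}
\le\frac{x_j(a_k+w_j)}{a_k}\le z_j(z_j+1).
\]
Define $u_k=d_k$ and $u_{j+1}=u_j(u_j+1)$. Then for all $j\ge k$
\begin{equation}
\label{bounded}
u_j\ge z_j\ge\frac{t_j}{2\sqrt{a_k}}\ge\frac{d_j}{2\sqrt{a_k}} .
\end{equation}

\subsubsection{}
Put $e_j=d_j/u_j$. By \eqref{greedy}, $e_j\ge1$ and
\[
e_{j+1}\ge e_j\,\frac{e_ju_j+1}{u_j+1}\ge e_j\,\frac{e_j+1}2 .
\]
If some $e_j$ exceeded $1$, the sequence $e_j$ would be unbounded,
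contrary to \eqref{bounded}. So $d_j=u_j$ for all $j\ge k$. By the
equality case of \eqref{greedy}, these numbers are integers. This
proves Theorem \ref{main} with $n_0=k$.\qed

\medskip
The next example shows what the proof does in the conjectured extremal
case.

\begin{example}
Put $q_0=1$. On $V=\PP^{n-1}$ take general hyperplanes
$D,P_0,\dots,P_{n-1}$ and let
$\Delta=\sum\bigl(1-\frac1{q_i+1}\bigr)P_i$. This is a triple of level
$n$ with $x=w=q_n$ and $a=1$. It corresponds to the hypersurface
$\sum z_i^{q_i+1}=0$. The small divisor is $P_{n-1}$, with
$\beta=1/(q_{n-1}+1)$ and $r+\beta=1/q_{n-1}$. Lemma \ref{descent}
restricts to $P_{n-1}$ and returns the same example at level $n-1$. The
first inequality in \eqref{step} becomes $q_n=q_{n-1}(1+q_{n-1})$.
\end{example}

\subsection*{Concluding remark}
(i) Our $n_0$ is not effective, because Lemma \ref{growth} gives no
rate of convergence and $k$ comes from a diagonal argument. What is
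left of Conjecture \ref{conj} is the equality $d_{n_0}=q_{n_0}$.

(ii) Lemma \ref{descent} does not preserve the class of thresholds on
smooth varieties. We do not know whether Theorem \ref{main} holds for
that smaller class.

\end{document}
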